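\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repA}{Theorem \ref{t:main}}
\newtheorem*{repB}{Theorem \ref{t:kernel}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\conbod}{\mathcal{K}^n}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Higher-Order Symmetric Kernels and the\\ K\"ovner--Besicovitch Measure of Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1956, Stein showed that every convex body in $\R^n$ has a centrally symmetric convex subset carrying at least $2^{-n}$ of its volume. Simplices show that the base $1/2$ cannot be raised above $2/e=0.7357\ldots$, and the solution of the slicing problem raises it by a small constant. We raise it to $(4/27)^{1/4}=0.6204\ldots$, with the centroid as the center of symmetry. The proof does not use isotropic constants. It rests on a new inequality for an $m$th-order version of the body $K\cap(-K)$, which is a counterpart, for sections, of Schneider's $m$th-order difference body. We also obtain a version for log-concave functions and a sharp inequality between the polars of the first- and second-order difference bodies.
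\end{abstract}

\noindent\textbf{Keywords:} measure of symmetry, symmetric kernel, higher-order difference bodies, fiber symmetrization, Milman--Pajor inequality, log-concave functions.

\smallskip
\noindent\textbf{MSC Classification:} 52A40, 52A23; Secondary: 52A38, 26D15.

\section{Introduction}

Let $\conbod$ be the set of \textit{convex bodies} in $\R^n$, that is, of compact convex sets with non-empty interior. We write $\vol_n$ for Lebesgue measure and $o$ for the origin. A convex body is \textit{origin-symmetric} if $K=-K$, and \textit{centered} if its centroid is $o$.

\subsection{The symmetric kernel and the K\"ovner--Besicovitch measure}

The asymmetry of $K\in\conbod$ can be measured by volume from the outside or from the inside. From the outside, one compares $K$ with its difference body $DK=K+(-K)$. The Rogers--Shephard inequality \cite{RS57} then identifies simplices as the extreme case. From the inside, one asks for the largest centrally symmetric subset of $K$. This gives the \textit{K\"ovner--Besicovitch measure of symmetry}
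\[
\Delta_{KB}(K)=\max_{z\in\R^n}\frac{\vol_n(K\cap(z-K))}{\vol_n(K)}.
\]
In the plane its minimum is $2/3$, attained by triangles \cite{Bes48}. Simplices are conjectured to be minimizers in every dimension; see \cite{Gru63,HSTV22}. Their measure of symmetry was computed by F\'ary and R\'edei \cite{FR50}, and it equals $(2/e+o(1))^n$.

The classical lower bound is $\Delta_{KB}(K)\ge 2^{-n}$, due to Stein \cite{Ste56}. The \textbf{Milman--Pajor inequality} \cite{MP00} says that the centroid is a good enough center: for centered $K$, the \textit{symmetric kernel} $K\cap(-K)$ satisfies
\begin{equation}\label{eq:MP}
\vol_n(K\cap(-K))\ge 2^{-n}\vol_n(K).
\end{equation}
Huang, Slomka, Tkocz and Vritsiou \cite{HSTV22} used thin-shell estimates to gain a factor $e^{c\sqrt n}$ over these bounds. Campos, van Hintum, Morris and Tiba \cite{CHMT24} gained a factor $\exp(cn/L_K^2)$, where $L_K$ is the isotropic constant of $K$. Isotropic constants are bounded, by the theorem of Klartag and Lehec \cite{KL25}; the optimal bound is given in the recent preprint \cite{OAI26}. Hence $\Delta_{KB}(K)\ge(\frac12+c)^n$ for some absolute $c>0$. This is the best published bound that we know of, and the constant $c$ that the argument supplies is very small.

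Our main result is the following.

\begin{theorem}\label{t:main}
Let $n\in\N$ and let $K\in\conbod$ be centered. Then
\[
\vol_n(K\cap(-K))\ \ge\ \left(\frac{4}{27}\right)^{n/4}\vol_n(K).
\]
In particular, $\Delta_{KB}(K)\ge(4/27)^{n/4}>0.62^{\,n}$ for every $K\in\conbod$.
\end{theorem}

On the logarithmic scale, Theorem~\ref{t:main} covers more than half of the distance from $1/2$ to $2/e$. It does not reach the conjectured base $2/e$. Appendix~\ref{s:app} isolates an inequality that would give it.

\subsection{Higher-order symmetric kernels}

For $m\in\N$, we write $\bar x=(x_1,\dots,x_m)$, with $x_i\in\R^n$, for a point of $\R^{nm}$. Schneider \cite{Sch70} introduced the $m$th-order difference body
\[
D^m(K)=\{(z_0-z_1,\dots,z_0-z_m): z_0,\dots,z_m\in K\}\subset\R^{nm}.
\]
Haddad, Langharst, Putterman, Roysdon and Ye \cite{HLPRY25} developed this idea into a higher-order theory of projection, centroid and radial mean bodies. Up to a linear map, $D^m(K)$ is the projection of $K^{m+1}$ onto the subspace $\{z_0+\dots+z_m=o\}$. We study the section of $K^{m+1}$ by the same subspace.

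\begin{definition}
The \textit{$m$th-order symmetric kernel} of $K_0,\dots,K_m\in\conbod$ is
\[
T^m(K_0,\dots,K_m)=\{\bar x\in K_1\times\dots\times K_m:\ -(x_1+\dots+x_m)\in K_0\}.
\]
We abbreviate $T^m(K,\dots,K)$ to $T^mK$. Thus $T^1K=K\cap(-K)$.
\end{definition}

The main tool of this paper bounds a kernel of any order from above by a kernel of order one.

\begin{theorem}[The $m$th-order kernel inequality]\label{t:kernel}
Let $m\in\N$, let $K_0,\dots,K_m\in\conbod$, and put $M=K_0+\dots+K_m$. Then
\[
\vol_{nm}\big(T^m(K_0,\dots,K_m)\big)\ \le\ (2\sqrt m)^{-nm}\,\vol_n(M\cap(-M))^m.
\]
For $m=1$ and $m=2$ the constant is best possible in every dimension.
\end{theorem}

The proof uses a fiber symmetrization in the sense of McMullen \cite{McM99} and of Bianchi, Gardner and Gronchi \cite{BGG17}. In \cite{HLPRY25}, such a symmetrization is applied to the $m$-dimensional fibers determined by a direction in $\R^n$. We apply it to the $n$-dimensional fibers determined by a direction in $\R^m$. In effect, this carries out Steiner symmetrizations on the \textit{constraints} that define $T^m$ and turns a simplex of constraints into a cross-polytope. The mechanism is the one behind the Rogers--Brascamp--Lieb--Luttinger inequality \cite{Rog57,BLL74}. It also gives a sharp lower bound for $\vol_{2n}(T^2K)$ when $K$ is origin-symmetric (Proposition~\ref{p:hex}).

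Theorem~\ref{t:main} follows from Theorem~\ref{t:kernel} by a self-improvement argument. The case $m=3$ bounds $T^1K$ from below by $T^3K$. The case $m=2$ bounds $T^3K$ from below by the overlap of an auxiliary log-concave function with its reflection. Letting $m\to\infty$, we bound this overlap by the very constant that we are trying to estimate. The result is an inequality of the form $\kappa^3\ge c\kappa$. Repeated convolutions of the uniform measure also appear in \cite{HSTV22,CHMT24}, where they are controlled by concentration estimates.

\subsection{Polars of higher-order difference bodies}

Let $D^{\circ}K$ and $D^{m,\circ}K$ be the polar bodies of $DK$ and $D^m(K)$. For $K$ of given volume, Haddad, Langharst, Livshyts and Putterman \cite{HLLP25} showed that ellipsoids maximize the volume of $D^{m,\circ}K$. Lian and Xue \cite{LX26} deduced from the symmetric Mahler inequality that simplices minimize the volume of $D^\circ K$. Applied to cones, Theorem~\ref{t:kernel} compares different orders with each other.

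\begin{corollary}\label{c:polar}
For $K\in\conbod$ and $m\in\N$,
\[
\frac{(nm)!}{(nm+m)!}\,\vol_{nm}(D^{m,\circ}K)\ \le\ m^{-(n+1)m/2}\left(\frac{\vol_n(D^\circ K)}{n+1}\right)^m .
\]
For $m=2$ this reads
\[
\vol_{2n}(D^{2,\circ}K)\le\frac{2n+1}{2^n(n+1)}\,\vol_n(D^\circ K)^2,
\]
and equality holds when $K$ is a simplex.
\end{corollary}

\subsection{Log-concave functions}

A non-negative function $f$ on $\R^n$ with $0<\int f<\infty$ is called \textit{centered} if $\int xf(x)\,dx=o$. Theorem~\ref{t:main} has the following functional form.

\begin{corollary}\label{c:func}
Every centered log-concave function $f$ on $\R^n$ satisfies
\[
\int_{\R^n}\sqrt{f(x)f(-x)}\,dx\ \ge\ \left(\frac{4}{27}\right)^{n/4}\int_{\R^n}f(x)\,dx.
\]
\end{corollary}

Section~\ref{s:pre} collects the classical inequalities that we use. In Section~\ref{s:kernel} we prove Theorem~\ref{t:kernel} and Corollary~\ref{c:polar}. In Section~\ref{s:main} we prove Theorem~\ref{t:main} and Corollary~\ref{c:func}. Appendix~\ref{s:app} compares our constants with the conjectured ones.

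\section{Preliminaries}\label{s:pre}

\subsection{Background from Convex Geometry}

Our general reference is \cite{Sch14}. By the Brunn--Minkowski inequality, every compact convex set $A\subset\R^n$ satisfies
\begin{equation}\label{eq:BM}
\vol_n(A+(-A))\ge 2^n\vol_n(A).
\end{equation}
We write $h_K(y)=\max_{x\in K}\langle x,y\rangle$ for the support function of $K$. If $L\subset\R^d$ is a convex body with $o$ in its interior, its polar is $L^\circ=\{h_L\le1\}$. Integration in polar coordinates gives, for $k\in\N$,
\begin{equation}\label{eq:beta}
\int_{\R^d}\frac{(1-h_L(y))_+^k}{k!}\,dy=\frac{d!}{(d+k)!}\,\vol_d(L^\circ).
\end{equation}

We need the geometric Brascamp--Lieb inequality; see \cite{Ball89,Bar98} and \cite[Proposition 2.8]{BCCT08}.

\begin{lemma}\label{l:BL}
Let $B_1,\dots,B_r:\R^d\to\R^n$ be linear maps and let $c_1,\dots,c_r>0$. Suppose that $B_kB_k^t=I_n$ for every $k$ and that $\sum_k c_kB_k^tB_k=I_d$. Then, for non-negative integrable functions $f_1,\dots,f_r$ on $\R^n$,
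\[
\int_{\R^d}\prod_{k=1}^r f_k(B_kx)^{c_k}\,dx\le\prod_{k=1}^r\Big(\int_{\R^n}f_k\Big)^{c_k}.
\]
\end{lemma}

\subsection{Log-Concave Functions}

A log-concave function with finite positive integral is bounded and decays exponentially. It agrees almost everywhere with an upper semicontinuous log-concave function. By Pr\'ekopa's theorem \cite{Pre73}, a convolution of such functions is log-concave. We write $f^{\star k}$ for the $k$-fold convolution of $f$ with itself, $\chi_K$ for the indicator function of $K$, and $\Cov(p)$ for the covariance matrix of a probability density $p$.

The next lemma is the Jensen argument of Spingarn \cite{Spi93} and of Milman and Pajor \cite{MP00}.

\begin{lemma}\label{l:jensen}
Let $p$ be a centered log-concave probability density on $\R^n$. Then
\[
p(o)\ge(2\pi e)^{-n/2}\det\Cov(p)^{-1/2}.
\]
If $p$ vanishes outside a convex body $A$, then also $p(o)\ge 1/\vol_n(A)$.
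\end{lemma}

\begin{proof}
The barycenter $o$ is an interior point of $\{p>0\}$, and $\log p$ is concave. By Jensen's inequality, $\log p(o)\ge\int p\log p$. The entropy $-\int p\log p$ is at most that of the Gaussian with covariance $\Cov(p)$. If $p$ vanishes outside $A$, the entropy is also at most $\log\vol_n(A)$.
\end{proof}

For centered $K$, the second bound applied to $p=\chi_K^{\star2}/\vol_n(K)^2$ and $A=2K$ is exactly \eqref{eq:MP}.

\section{The $m$th-Order Kernel Inequality}\label{s:kernel}

\subsection{Fiber Symmetrization}

For $P\subset\R^d\times\R^n$ and $w\in\R^d$, let $P_w=\{y\in\R^n:(w,y)\in P\}$.

\begin{lemma}\label{l:fiber}
Let $P,P'\subset\R^d\times\R^n$ be compact convex sets. Suppose that $y-y'\in P'_w$ whenever $w\in\R^d$ and $y,y'\in P_w$. Then $\vol_{d+n}(P')\ge2^n\vol_{d+n}(P)$.
\end{lemma}

\begin{proof}
By \eqref{eq:BM}, we have $\vol_n(P'_w)\ge2^n\vol_n(P_w)$ for every $w$. Integrate over $w$.
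\end{proof}

We restate Theorem~\ref{t:kernel} before proving it.

\begin{repB}
Let $m\in\N$, let $K_0,\dots,K_m\in\conbod$, and put $M=K_0+\dots+K_m$. Then
\[
\vol_{nm}\big(T^m(K_0,\dots,K_m)\big)\ \le\ (2\sqrt m)^{-nm}\,\vol_n(M\cap(-M))^m.
\]
For $m=1$ and $m=2$ the constant is best possible in every dimension.
\end{repB}

\begin{proof}
For $0\le j\le m$, put $M_j=K_0+\dots+K_j$. Let $P^j$ be the set of all $\bar x\in\R^{nm}$ such that
\[
x_i\in K_i\quad\text{for all } i>j,
\qquad\text{and}\qquad
\sum_{i\le j}\varepsilon_ix_i-\sum_{i>j}x_i\in M_j\quad\text{for all }\varepsilon\in\{-1,1\}^j .
\]
Each $P^j$ is compact and convex, and $P^0=T^m(K_0,\dots,K_m)$. We claim that
\begin{equation}\label{eq:step}
\vol_{nm}(P^j)\ge2^n\vol_{nm}(P^{j-1}),\qquad 1\le j\le m.
\end{equation}

Fix all the variables $x_i$ with $i\ne j$. We may assume that $x_i\in K_i$ for $i>j$, since otherwise the corresponding fiber of $P^{j-1}$ is empty. For $\varepsilon\in\{-1,1\}^{j-1}$, set
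\[
w_\varepsilon=\sum_{i<j}\varepsilon_ix_i-\sum_{i>j}x_i .
\]
The fibers of $P^{j-1}$ and $P^j$ in the variable $x_j$ are, respectively,
\begin{align*}
A&=\{y\in K_j:\ w_\varepsilon-y\in M_{j-1}\text{ for all }\varepsilon\},\\
A'&=\{z\in\R^n:\ w_\varepsilon+z\in M_j\text{ and }w_\varepsilon-z\in M_j\text{ for all }\varepsilon\}.
\end{align*}
Let $y,y'\in A$. Then
\[
w_\varepsilon+(y-y')=(w_\varepsilon-y')+y\in M_{j-1}+K_j=M_j .
\]
Exchanging $y$ and $y'$ gives $w_\varepsilon-(y-y')\in M_j$. Hence $y-y'\in A'$, and \eqref{eq:step} follows from Lemma~\ref{l:fiber}.

It remains to bound the volume of $P^m$ from above. The set of signs is invariant under $\varepsilon\mapsto-\varepsilon$. Therefore, with $L=M\cap(-M)$,
\[
P^m=\Big\{\bar x\in\R^{nm}:\ \sum_{i=1}^m\varepsilon_ix_i\in L\ \text{ for all }\varepsilon\in\{-1,1\}^m\Big\}.
\]
Put $B_\varepsilon\bar x=m^{-1/2}\sum_i\varepsilon_ix_i$ and $c_\varepsilon=m2^{-m}$. Then $B_\varepsilon B_\varepsilon^t=I_n$. Since $2^{-m}\sum_\varepsilon\varepsilon_i\varepsilon_k=\delta_{ik}$, we also have $\sum_\varepsilon c_\varepsilon B_\varepsilon^tB_\varepsilon=I_{nm}$. Apply Lemma~\ref{l:BL} with every $f_\varepsilon$ equal to the indicator function of $m^{-1/2}L$. As $\sum_\varepsilon c_\varepsilon=m$, this yields
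\begin{equation}\label{eq:BLstep}
\vol_{nm}(P^m)\le\vol_n(m^{-1/2}L)^m=m^{-nm/2}\vol_n(L)^m .
\end{equation}
By \eqref{eq:step}, $\vol_{nm}(P^0)\le2^{-nm}\vol_{nm}(P^m)$. Together with \eqref{eq:BLstep}, this is the asserted inequality.

For the last statement, take $K_0=\dots=K_m=[-1,m]^n$. Then $T^m(K_0,\dots,K_m)$ is a product of $n$ simplices, each of volume $(m+1)^m/m!$, and $M\cap(-M)=[-m-1,m+1]^n$. Thus
\begin{equation}\label{eq:example}
\vol_{nm}\big(T^m(K_0,\dots,K_m)\big)=(2^mm!)^{-n}\,\vol_n(M\cap(-M))^m .
\end{equation}
Finally, $m!=m^{m/2}$ for $m=1,2$.
\end{proof}

We will use Theorem~\ref{t:kernel} as a pointwise inequality between convolution powers.

\begin{corollary}\label{c:conv}
Let $K\in\conbod$ and write $F_k=\chi_K^{\star k}$. Then, for every $m\in\N$ and $w\in\R^n$,
\[
F_{m+1}\big((m+1)w\big)\le\left(\frac{m+1}{2\sqrt m}\right)^{nm}F_2(2w)^m .
\]
In particular, for every $y\in\R^n$,
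\begin{equation}\label{eq:two}
F_2(y)^2\ge\left(\frac89\right)^nF_3\Big(\frac32y\Big),
\end{equation}
and
\begin{equation}\label{eq:three}
F_2(o)^3\ge\left(\frac{3\sqrt3}{8}\right)^nF_4(o).
\end{equation}
\end{corollary}

\begin{proof}
Translating each variable of integration by $w$ shows that
\[
F_{m+1}((m+1)w)=\vol_{nm}(T^m(K-w)).
\]
Apply Theorem~\ref{t:kernel} with every $K_i$ equal to $K-w$. Then $M=(m+1)(K-w)$, and so
\[
\vol_n(M\cap(-M))=(m+1)^n\vol_n(T^1(K-w))=(m+1)^nF_2(2w).
\]
This proves the first inequality. The cases $m=2$ and $m=3$ give \eqref{eq:two} and \eqref{eq:three}.
\end{proof}

\subsection{Two Sharp Inequalities of Second Order}

The results of this subsection are not needed for Theorem~\ref{t:main}.

\begin{proof}[Proof of Corollary~\ref{c:polar}]
Translating $K$ does not change $D^m(K)$, so we may assume that $o$ is an interior point of $K$. In $\R^{n+1}$, consider
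\[
C=\{(y,t):t\ge h_K(y)\},\qquad C_1=C\cap\{t\le1\},\qquad u=(o,1).
\]
We apply Theorem~\ref{t:kernel} in $\R^{n+1}$, with every $K_i$ equal to $C_1-u/(m+1)$. The kernel is a translate of
\[
E_m=\{(\ell_1,\dots,\ell_m)\in C^m:\ u-\ell_1-\dots-\ell_m\in C\},
\]
because the constraints $t\le1$ hold automatically on $E_m$. The definition of $D^m(K)$ gives
\[
h_{D^m(K)}(-\bar y)=h_K\Big(-\sum_iy_i\Big)+\sum_ih_K(y_i).
\]
Write $\ell_i=(y_i,t_i)$ and integrate first in $t_1,\dots,t_m$. By \eqref{eq:beta},
\[
\vol_{(n+1)m}(E_m)=\int_{\R^{nm}}\frac{(1-h_{D^m(K)}(-\bar y))_+^m}{m!}\,d\bar y=\frac{(nm)!}{(nm+m)!}\,\vol_{nm}(D^{m,\circ}K).
\]
On the other side, $M\cap(-M)=(C-u)\cap(u-C)=2E_1-u$. Theorem~\ref{t:kernel} therefore says that
\[
\vol_{(n+1)m}(E_m)\le m^{-(n+1)m/2}\,\vol_{n+1}(E_1)^m,
\]
which is the claim.

Now let $K$ be a simplex with vertices $v_0,\dots,v_n$. The linear map $(y,t)\mapsto(t-\langle v_k,y\rangle)_{k=0}^n$ sends $C$ onto the positive orthant and $u$ to $(1,\dots,1)$. Let $J$ be the absolute value of its determinant. Then $E_1$ has volume $J^{-1}$ and $E_2$ has volume $2^{-(n+1)}J^{-2}$. So equality holds for $m=2$.
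\end{proof}

\begin{proposition}\label{p:hex}
If $K\in\conbod$ is origin-symmetric, then
\[
\vol_{2n}(T^2K)\ge\left(\frac34\right)^n\vol_n(K)^2 .
\]
Equality holds for parallelotopes.
\end{proposition}

\begin{proof}
Consider the sets
\[
P=\Big\{(w,y):y\in K,\ w+\frac y3\in K\Big\},\qquad
P'=\Big\{(w,z):\frac z2\in K,\ \frac{3w+z}4\in K,\ \frac{3w-z}4\in K\Big\}.
\]
Let $y,y'\in P_w$ and put $z=y-y'$. Since $K=-K$, we have $z/2\in K$ and
\[
\frac{3w+z}{4}=\frac34\Big(w+\frac y3\Big)+\frac14(-y')\in K .
\]
Exchanging $y$ and $y'$ gives $(3w-z)/4\in K$. By Lemma~\ref{l:fiber}, $\vol_{2n}(P')\ge2^n\vol_n(K)^2$. The map $(w,z)\mapsto\frac14(z+3w,z-3w)$ has Jacobian $(3/8)^n$ and sends $P'$ onto $T^2K$. This proves the inequality. For the equality, note that $T^2[-1,1]^n$ is a product of $n$ hexagons of area $3$.
\end{proof}

\section{The Symmetric Kernel of a Centered Convex Body}\label{s:main}

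Define
\[
\kappa=\inf\left\{\left(\frac{\vol_d(A\cap(-A))}{\vol_d(A)}\right)^{1/d}:\ d\in\N,\ A\in\mathcal K^d\text{ centered}\right\}.
\]
By \eqref{eq:MP}, we have $\kappa\ge1/2$. It is essential below that the infimum runs over all dimensions.

\subsection{From Bodies to Functions}

The level sets of a centered log-concave function need not be centered, so the definition of $\kappa$ cannot be applied to them directly. We pass to higher order, where permutation symmetry centers every level set.

\begin{proposition}\label{p:func}
Every centered log-concave function $f$ on $\R^n$ satisfies
\[
\int_{\R^n}\sqrt{f(x)f(-x)}\,dx\ge\kappa^n\int_{\R^n}f(x)\,dx .
\]
\end{proposition}

\begin{proof}
We may assume that $f$ is an upper semicontinuous probability density. Fix $m\in\N$. For $\bar x\in\R^{nm}$, put $x_0=-(x_1+\dots+x_m)$ and
\[
f_m(\bar x)=\prod_{i=0}^mf(x_i).
\]
Then $f_m$ is log-concave and $\int f_m=f^{\star(m+1)}(o)$. For $t>0$, the set $A_t=\{f_m\ge t\}$ is compact and convex.

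Each permutation of $x_0,\dots,x_m$ defines an invertible linear map of $\R^{nm}$ that preserves $A_t$. Suppose that $A_t$ has positive volume. Its centroid $\bar c$ is fixed by all of these maps, so $c_0=c_1=\dots=c_m$. These vectors sum to $o$, and hence $\bar c=o$. It follows that, for every $t>0$,
\[
\vol_{nm}(A_t\cap(-A_t))\ge\kappa^{nm}\vol_{nm}(A_t).
\]
Integrating over $t$ gives
\begin{equation}\label{eq:layer}
\int_{\R^{nm}}\min\{f_m(\bar x),f_m(-\bar x)\}\,d\bar x\ge\kappa^{nm}f^{\star(m+1)}(o).
\end{equation}

Let $q(x)=\sqrt{f(x)f(-x)}$. A minimum is at most a geometric mean, so the integrand in \eqref{eq:layer} is at most
\[
\prod_{i=0}^mq(x_i)\le\Big(\sup_{\R^n}f\Big)\prod_{i=1}^mq(x_i).
\]
The density $f^{\star(m+1)}$ is centered and log-concave, and its covariance matrix is $(m+1)\Cov(f)$. Thus \eqref{eq:layer} and Lemma~\ref{l:jensen} give
\[
\Big(\sup_{\R^n}f\Big)\Big(\int_{\R^n}q\Big)^m\ge\kappa^{nm}\,\big(2\pi e(m+1)\big)^{-n/2}\det\Cov(f)^{-1/2}.
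\]
Take $m$th roots and let $m\to\infty$.
\end{proof}

\subsection{The Self-Improvement Argument}

We can now prove the main result, which we state again.

\begin{repA}
Let $n\in\N$ and let $K\in\conbod$ be centered. Then
\[
\vol_n(K\cap(-K))\ \ge\ \left(\frac{4}{27}\right)^{n/4}\vol_n(K).
\]
In particular, $\Delta_{KB}(K)\ge(4/27)^{n/4}>0.62^{\,n}$ for every $K\in\conbod$.
\end{repA}

\begin{proof}[Proofs of Theorem~\ref{t:main} and Corollary~\ref{c:func}]
Let $K\in\conbod$ be centered and write $F_k=\chi_K^{\star k}$. The function $F_3$ is centered and log-concave, and its integral is $\vol_n(K)^3$. We use \eqref{eq:two} at $y$ and at $-y$, substitute $x=\frac32y$, and apply Proposition~\ref{p:func} to $F_3$. This gives
\begin{align*}
F_4(o)=\int_{\R^n}F_2(y)F_2(-y)\,dy
&\ge\left(\frac89\right)^n\int_{\R^n}\sqrt{F_3\big(\tfrac32y\big)F_3\big(-\tfrac32y\big)}\,dy\\
&=\left(\frac{16}{27}\right)^n\int_{\R^n}\sqrt{F_3(x)F_3(-x)}\,dx\\
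&\ge\left(\frac{16}{27}\,\kappa\right)^n\vol_n(K)^3 .
\end{align*}
Since $F_2(o)=\vol_n(K\cap(-K))$, inequality \eqref{eq:three} now yields
\[
\left(\frac{\vol_n(K\cap(-K))}{\vol_n(K)}\right)^{3/n}\ge\frac{3\sqrt3}{8}\cdot\frac{16}{27}\,\kappa=\frac{2\sqrt3}{9}\,\kappa .
\]
This holds for every $n$ and every centered $K\in\conbod$. Taking the infimum, we obtain
\[
\kappa^3\ge\frac{2\sqrt3}{9}\,\kappa .
\]
As $\kappa>0$, it follows that $\kappa^4\ge4/27$. This is the first assertion of Theorem~\ref{t:main}. The second follows because $\Delta_{KB}$ is invariant under translations. Corollary~\ref{c:func} follows from Proposition~\ref{p:func}.
\end{proof}

\begin{remark}
A weaker bound for $\Delta_{KB}$ needs only \eqref{eq:two}. Integrating that inequality gives $\int F_2^2\ge(16/27)^n\vol_n(K)^3$. Since $\int F_2=\vol_n(K)^2$, we get
\[
\Delta_{KB}(K)\ge(16/27)^n=(0.5925\ldots)^n .
\]
The same bound can be reached by classical means, and we make no claim of priority for it. Indeed, $\int F_2^2=\int g_K^2$, where $g_K=\chi_K\star\chi_{-K}$ is the covariogram. The concavity of $g_K^{1/n}$ on its support gives
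\[
g_K\big(\tfrac23x\big)^2\ge(8/9)^n\vol_n(K)\,g_K(x),
\]
and one integrates over $x$. For a simplex, $\int g_K^2=\binom{2n}{n}\binom{3n}{n}^{-1}\vol_n(K)^3$. So $16/27$ is the best base that an estimate of the mean square of $F_2$ can give. Theorem~\ref{t:main} goes beyond it.
\end{remark}

\appendix
\section{The kernel inequality versus the conjectured bound}\label{s:app}

Consider the centered density $f(x)=e^{-(x+1)}\chi_{[-1,\infty)}(x)$ on $\R$. It satisfies $\int\sqrt{f(x)f(-x)}\,dx=2/e$. Proposition~\ref{p:func} and Theorem~\ref{t:main} therefore give
\[
(4/27)^{1/4}\le\kappa\le 2/e .
\]
The example \eqref{eq:example} suggests that $m^{m/2}$ might be replaced by $m!$ in Theorem~\ref{t:kernel}. For equal bodies this would read
\begin{equation}\label{eq:conj}
\vol_{nm}(T^mK)\le\left(\frac{(m+1)^m}{2^m\,m!}\right)^n\vol_n(K\cap(-K))^m
\qquad\text{for all }n\in\N,\ K\in\conbod .
\end{equation}
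Theorem~\ref{t:kernel} proves \eqref{eq:conj} for $m\le2$. We do not know whether it holds for any $m\ge3$. The next statement is therefore conditional.

\begin{proposition}
If \eqref{eq:conj} holds for $m=3$, then $\kappa\ge2/3$. If it holds for infinitely many $m$, then $\kappa=2/e$.
\end{proposition}

\begin{proof}
For $m=3$, inequality \eqref{eq:conj} replaces $3\sqrt3/8$ by $3/4$ in \eqref{eq:three}. The proof of Theorem~\ref{t:main} then gives $\kappa^2\ge4/9$.

For general $m$, let $K$ be centered. Apply Lemma~\ref{l:jensen} to $F_{m+1}/\vol_n(K)^{m+1}$ with $A=(m+1)K$. This gives
\[
\vol_{nm}(T^mK)=F_{m+1}(o)\ge(m+1)^{-n}\vol_n(K)^m .
\]
Combined with \eqref{eq:conj}, it yields $\kappa\ge2\big(m!/(m+1)^{m+1}\big)^{1/m}$. The right-hand side tends to $2/e$ as $m\to\infty$.
\end{proof}

\end{document}
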